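\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ep}{\varepsilon}
\newcommand{\bch}{\bar{\mathcal H}}
\newcommand{\ce}{\mathcal E}
\newcommand{\ct}{\mathcal T}
\newcommand{\cz}{\mathcal Z}
\newcommand{\cd}{\mathcal D}
\newcommand{\ci}{\mathcal I}
\newcommand{\bb}{\mathbf B}
\newcommand{\bw}{\mathbf w}
\newcommand{\1}{\mathbf 1}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[The Eyring--Kramers law for fractional RDEs]{On exit times of differential systems driven by a fractional Brownian motion: the Eyring--Kramers law}
\author{Claude}
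\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the time at which a differential system, perturbed by a fractional Brownian motion of size $\ep$ with Hurst parameter $H>1/4$, leaves a domain containing a stable equilibrium. We first prove the Arrhenius law. Then, when the cheapest escape control is unique and non-degenerate, we show that the exit time is asymptotically exponential and we compute its rate up to a factor $1+o(1)$. The prefactor is constant if the escape goes through a saddle point, and of order $\ep^{1-1/H}$ if the optimal path touches the boundary. No gradient structure is needed, and irreversible diffusions are included as the case $H=1/2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $B=(B^1,\dots,B^d)$ be a fractional Brownian motion indexed by $\R$, with Hurst parameter $H\in(1/4,1)$. Its components are independent centered Gaussian processes vanishing at $0$, whose increments over an interval of length $t$ have variance $t^{2H}$. This paper deals with the equation
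\begin{equation}\label{eq:sde}
X_t=x+\int_0^tV_0(X_s)\,ds+\ep\sum_{i=1}^d\int_0^tV_i(X_s)\,dB^i_s
\end{equation}
in $\R^n$, taken in the Young sense if $H>1/2$ and in the geometric rough paths sense otherwise. Given a domain $D$ containing a stable equilibrium of $V_0$, we ask for the law of the hitting time
\[
\tau=\inf\{t\ge0:\ X_t\notin D\}
\]
as $\ep\to0$. This is Kramers' problem. Three groups of earlier results are relevant.
\begin{itemize}
\item On bounded time intervals the law of $X$ is well studied. Baudoin, Nualart, Ouyang and Tindel \cite{BNOT} obtained density bounds and capacity estimates for hitting probabilities; see \cite{GW,BGW} for recent developments. Large deviations and Laplace asymptotics are in \cite{MS,In}. These results do not reach the exponentially long times at which $\tau$ occurs.
\item For $H=1/2$, the order of $\log\tau$ is due to Freidlin and Wentzell \cite{FW}, and the exponential limit law to Day \cite{Day}. The sharp rate, known as the Eyring--Kramers law, was derived from capacities for reversible diffusions in \cite{BEGK}, and for irreversible diffusions with a Gibbs invariant measure in \cite{LMS,LM,LS}. A formula for general irreversible diffusions was obtained formally by Bouchet and Reygner \cite{BR}. All these works rely on the Markov property.
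\item Without the Markov property, sharp rates are classical for Gaussian processes \cite{Pi}, hence for linear equations. For nonlinear equations we know of formal path integral computations with colored noise \cite{LMK}, and of numerical and heuristic work with fractional noise \cite{SG}, but of no proof.
\end{itemize}
Our aim is to prove the Eyring--Kramers law for \eqref{eq:sde}. We write $V=(V_1,\dots,V_d)$, and the following is assumed throughout.

\begin{hypothesis}\label{hyp:basic}
The fields $V_0,\dots,V_d$ belong to $C_b^\infty(\R^n)$. The domain $D=\{f<0\}$ is bounded and connected, with $f$ smooth and $\nabla f\ne0$ on $\partial D=\{f=0\}$. The matrix $VV^*$ is positive definite on $\bar D$. There is a point $o\in D$ with $V_0(o)=0$, at which all eigenvalues of $DV_0$ have negative real part. The orbit of $V_0$ issued from $x$ stays in $D$ and converges to $o$.
\end{hypothesis}

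Let $(\bch,\|\cdot\|)$ be the Cameron--Martin space of $B$ on the whole line, and let $\theta_sl=l_{s+\cdot}-l_s$. For $l\in\bch$, the equation $dy=V_0(y)dt+V(y)dl$ has exactly one solution $x^l$ on $\R$ that tends to $o$ at $-\infty$ (see Section~\ref{sec:arr}). We call $l$ \emph{safe} if $x^l$ stays in $D$ and tends to $o$ at $+\infty$. The \emph{activation energy} is
\[
\ce=\inf\{\tfrac12\|l\|^2:\ l\text{ is not safe}\},
\]
and a control attaining this infimum is called an \emph{instanton}. For $H\neq1/2$ the norm is non-local in time, so there is no dynamic programming principle for $\ce$. Our results are as follows.

\smallskip\noindent\textbf{(1)} We first identify the exponential order of $\tau$.

\begin{theorem}\label{thm:arr}
We have $0<\ce<\infty$, instantons exist, and $\PP(\tau\le e^{(\ce-\eta)/\ep^2})\to0$ for every $\eta>0$. If every orbit of $V_0$ issued from $\bar D$ converges to $o$, then $\ep^2\log\tau\to\ce$ in probability and $\ep^2\log\EE\tau\to\ce$.
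\end{theorem}

\noindent\textbf{(2)} The sharp rate depends on the shape of the instanton.

\begin{hypothesis}\label{hyp:shape}
Up to time shifts there is a single instanton $h$. Its path $\gamma=x^h$ is of one of two types.
\begin{itemize}
\item[(a)] \emph{Boundary type:} $\gamma_0\in\partial D$, $\gamma_t\in D$ for $t\ne0$, and $\gamma_t\to o$ as $t\to+\infty$.
\item[(b)] \emph{Saddle type:} $\gamma$ stays in $D$ and converges to a hyperbolic equilibrium $z\in D$ of $V_0$ with a one-dimensional unstable manifold. One branch of this manifold stays in $D$ and converges to $o$. The other one leaves $\bar D$.
\end{itemize}
\end{hypothesis}

Consider the small $l$ for which $x^{h+l}$ lies on $\partial D$ at time $0$ in case (a), or follows $\gamma$ to $z$ in case (b). We show in Section~\ref{sec:local} that they form a smooth hypersurface $\{\Phi=0\}$, where
\[
\Phi(l)=\langle h,l\rangle+Q(l)+O(\|l\|^3)
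\]
and $Q$ is a quadratic form which extends to rough paths. In case (a), $\Phi(l)=\mu f(x_0^{h+l})$ for a Lagrange multiplier $\mu>0$, and we set $g_0=\mu V(\gamma_0)^*\nabla f(\gamma_0)$. In case (b), the derivative $\partial h=\frac{d}{ds}\theta_sh|_{s=0}$ exists in $\bch$. Put
\[
\ct=\{h\}^\perp\ \text{ in case (a)},\qquad \ct=\{h,\partial h\}^\perp\ \text{ in case (b)},
\]
and define a symmetric operator $\mathsf A$ on $\ct$ by $\langle\mathsf Al,l\rangle=2Q(l)$. It is Hilbert--Schmidt. The Hessian of the energy along the hypersurface is $I-\mathsf A\ge0$, and we make the usual assumption of the Laplace method.

\begin{hypothesis}\label{hyp:nondeg}
The number $1$ is not an eigenvalue of $\mathsf A$.
\end{hypothesis}

Let $\bb^\ct$ be the lift of $B$ with its one or two components along $\ct^\perp$ removed. With $\det_2$ denoting the Carleman--Fredholm determinant, set
\begin{equation}\label{eq:Z}
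\cz=\EE\,e^{Q(\bb^\ct)}=e^{\EE Q(\bb^\ct)}\,{\det}_2(I-\mathsf A)^{-1/2}.
\end{equation}
We also need the Pickands constant, in the form given by Dieker and Yakir \cite{DY}:
\begin{equation}\label{eq:pick}
\mathcal P_{2H}=\EE\bigg[\frac{\sup_{u\in\R}e^{\sqrt2B^1_u-|u|^{2H}}}{\int_\R e^{\sqrt2B^1_u-|u|^{2H}}du}\bigg]\in(0,\infty).
\end{equation}

\begin{theorem}\label{thm:main}
Assume Hypotheses \ref{hyp:basic}, \ref{hyp:shape} and \ref{hyp:nondeg}, and define
\begin{equation}\label{eq:rate}
\lambda_\ep=
\begin{cases}
\dfrac{\mathcal P_{2H}\,\cz}{\sqrt{2\pi}\,\|h\|}\Big(\dfrac{|g_0|^2}{2}\Big)^{\frac1{2H}}\ep^{1-\frac1H}\,e^{-\ce/\ep^2}&\text{in case (a)},\\[3mm]
\dfrac{\|\partial h\|}{2\pi\|h\|}\,\cz\,e^{-\ce/\ep^2}&\text{in case (b)}.
\end{cases}
\end{equation}
Then $\PP(\lambda_\ep\tau>t)\to e^{-t}$ for every $t\ge0$. If in addition every orbit of $V_0$ issued from $\bar D$ converges to $o$, then $\lambda_\ep\EE\tau\to1$.
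\end{theorem}

Thus long memory does not destroy the exponential law, and the power of $\ep$ in the prefactor depends on $H$ only for exits of boundary type. For $H=1/2$, the theorem covers irreversible diffusions with multiplicative noise, with no assumption on the invariant measure or on the smoothness of the quasi-potential.

\smallskip\noindent\textbf{(3)} Finally we check the hypotheses in two families of examples.

\begin{proposition}\label{prop:ex}
Hypotheses \ref{hyp:shape} and \ref{hyp:nondeg} hold in the following situations.

\emph{(i)} $H$ is arbitrary, $V_0$ is affine and $V$ is constant near $\bar D$, and the function $y\mapsto\langle y-o,\Sigma^{-1}(y-o)\rangle$ has a unique, non-degenerate minimum on $\partial D$. Here $\Sigma$ is the stationary covariance of the linear equation with $\ep=1$.

\emph{(ii)} $H$ is close to $1/2$, and $(V_0,V)$ is close in $C_b^\infty$ to a system $(-\nabla W,I)$ of the following kind. It has a saddle $z$ as in (b). The component $\mathcal W$ of $\{W<W(z)\}$ containing $o$ has closure in $D$, and the critical points of $W$ in this closure are exactly $o$ and $z$.
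\end{proposition}

Two limitations should be stated. We do not prove that the hypotheses are generic. In case (b) we obtain the limit law of $\tau$ but not its mean, which may be affected by wells of $D$ that the process rarely visits.

The proof takes place entirely on the Gaussian space. Its main steps are these.
\begin{itemize}
\item A concentration-compactness argument shows that the noise is close to a shifted instanton whenever an exit occurs.
\item Lin's method for heteroclinic orbits \cite{Lin} reduces the outcome of each such attempt to the sign of one functional.
\item We count successful attempts by a mixture of Cameron--Martin shifts, an idea of Siegmund and Yakir \cite{SY}, and we evaluate the result by a Laplace method in the spirit of \cite{BA,In}.
\item Hypercontractivity and the Chen--Stein method take the place of the Markov property.
\end{itemize}

Section~\ref{sec:prelim} collects the Gaussian and rough paths tools. Theorem~\ref{thm:arr} is proved in Section~\ref{sec:arr}. Sections~\ref{sec:local} and~\ref{sec:laplace} analyze a single attempt, and Section~\ref{sec:poisson} completes the proof of Theorem~\ref{thm:main}. The examples are treated in Section~\ref{sec:ex}.

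\smallskip\noindent\textbf{Notations:} The constants $c,C>0$ do not depend on $\ep$ and may change from line to line. We write $w_{st}=w_t-w_s$. A \emph{cell} is an interval $[k,k+1]$ with $k\in\mathbb Z$.

\section{Preliminary material}\label{sec:prelim}

\subsection{Rough paths and the Cameron--Martin space}
We have
\begin{equation}\label{eq:norm}
\|l\|^2=c_H\int_\R|\widehat{\dot l}(\xi)|^2|\xi|^{2H-1}d\xi .
\end{equation}
The shifts $\theta_s$ form a strongly continuous unitary group on $\bch$, and they tend weakly to $0$ as $|s|\to\infty$.

Fix $p>1/H$ and $q>\max\{1,(H+1/2)^{-1}\}$ such that $1/p+1/q>1$ and $1/q>1-2H$. This is possible because $H>1/4$. Let $\|\bw\|_k$ be the homogeneous $p$-variation norm of a geometric rough path $\bw$ on $[k,k+1]$, and let $|l|_k$ be the $q$-variation of $l$ there. We write $r\bw$ for the dilation of $\bw$, and $\bw+l$ for its Young translation. A \emph{solution driven by $\bw$} is a solution of $dy=V_0(y)dt+V(y)d\bw$.

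We use the following standard facts, for which we refer to \cite[Chapters 9--11 and 15]{FV} and to \cite{FV2,MS}.
\begin{itemize}
\item[(R1)] The lift $\bb$ of $B$ is the limit of its piecewise linear approximations, and $\|\bb\|_0$ has a Gaussian tail.
\item[(R2)] The $q$-variation of $l\in\bch$ on $[s,t]$ is at most $C\|l\||t-s|^H$, and the seminorm $|\cdot|_0$ is compact on $\bch$. Translation is continuous, with $\|\bw+l\|_k\le C(\|\bw\|_k+|l|_k)$. Almost surely, $\bb+l$ is the lift of $B+l$ for all $l\in\bch$.
\item[(R3)] On every bounded interval, $\ep\bb$ satisfies a large deviation principle with speed $\ep^{-2}$. The rate of a set is the infimum of $\frac12\|l\|^2$ over the $l\in\bch$ whose lift belongs to it.
\item[(R4)] On a bounded interval, the solution is smooth in its initial point and in any finite-dimensional parameter of the vector fields. These derivatives are continuous in the driver and bounded on bounded sets of drivers.
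\end{itemize}

\begin{lemma}\label{lem:count}
For $\delta,M>0$ there is $n_0$ such that each $l$ with $\|l\|\le M$ satisfies $|l|_k\ge\delta$ for at most $n_0$ integers $k$. In particular $|l|_k\to0$ as $|k|\to\infty$.
\end{lemma}

\begin{proof}
The set $\{\|l\|\le M,\ |l|_0\ge\delta\}$ is weakly compact and does not contain $0$. So there are $c>0$ and finitely many unit vectors $e_i$ such that each of its elements satisfies $\langle l,e_i\rangle\ge c$ for some $i$.

Fix $m>2M^2/c^2$. If $|l|_k\ge\delta$ for sufficiently many $k$, we can choose $m$ of them with the same index $i$, so far apart that the vectors $\theta_{-k}e_i$ have inner products at most $1/m$. The sum of these vectors has norm at most $\sqrt{2m}$. Hence $cm\le M\sqrt{2m}$, a contradiction.
\end{proof}

\subsection{Decoupling}
The correlation estimate behind the next lemma is a form of the local independence of fractional Brownian motion, due to Norros and Saksman \cite{NS}.

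\begin{lemma}\label{lem:dec}
Let $A$ depend on the increments of $B$ in $[-S,S]$. Let $\mathcal F$ be generated by the increments in $(-\infty,-RS]$ and in $[RS,\infty)$. For large $R$, with $\varrho=CR^{H-1}$, we have
\begin{gather}
\EE\big|\PP(A|\mathcal F)-\PP(A)\big|\le\PP(A)\big(\PP(A)^{-2\varrho^2}-1\big)^{1/2},\label{eq:dec1}\\
\PP(A\cap A')\le\big(\PP(A)\PP(A')\big)^{1/(1+\varrho)}\quad\text{for }A'\in\mathcal F.\label{eq:dec2}
\end{gather}
\end{lemma}

\begin{proof}
By scaling we take $S=1$, and we argue componentwise. Let $\xi=\int\phi\,dB$ have variance one, with $\phi$ a step function on $[-1,1]$, and let $l_t=\EE[B_t\xi]$. For $|t|\ge2$,
\[
\dot l_t=H(2H-1)\int\phi(r)|t-r|^{2H-2}dr .
\]
A $C^1$ function $u$ on $[-1,1]$ is the derivative of a path of norm at most $C\|u\|_{C^1}$, so $|\int\phi u|\le C\|u\|_{C^1}$. Therefore $|\dot l_t|+|t||\ddot l_t|\le C|t|^{2H-2}$.

Cut $\dot l$ into smooth pieces supported where $|t|\asymp2^jR$, $j\ge0$. By \eqref{eq:norm} and scaling, the primitive of the $j$th piece has norm at most $C(2^jR)^{H-1}$. Their sum is a path of norm at most $\varrho$ whose derivative is $\dot l$ outside $[-R,R]$. Hence $\xi$ has correlation at most $\varrho$ with every linear combination of the increments generating $\mathcal F$.

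By Nelson's hypercontractivity theorem \cite[Chapter 5]{Ja}, conditioning on $\mathcal F$ is then a contraction from $L^a$ to $L^b$, on functions of the increments in $[-1,1]$, whenever $\varrho^2(b-1)\le a-1$. The choice $(a,b)=(1+\varrho^2,2)$ gives \eqref{eq:dec1}. The choice $(a,b)=(1+\varrho,1+1/\varrho)$ gives \eqref{eq:dec2}.
\end{proof}

We combine this with the Chen--Stein bound of \cite[Theorem 1]{AGG}. For finitely many events $A_j$ and index sets $N_j\ni j$,
\begin{equation}\label{eq:agg}
\big|\PP(\text{no $A_j$ occurs})-e^{-\sum_j\PP(A_j)}\big|\le b_1+b_2+b_3,
\end{equation}
where
\begin{gather*}
b_1=\sum_j\sum_{i\in N_j}\PP(A_i)\PP(A_j),\qquad b_2=\sum_j\sum_{i\in N_j\setminus\{j\}}\PP(A_i\cap A_j),\\
b_3=\sum_j\EE\big|\PP(A_j\,|\,\1_{A_i},i\notin N_j)-\PP(A_j)\big|.
\end{gather*}

\begin{lemma}\label{lem:tail}
Suppose that, with probability at least $1/2$, every solution driven by $\ep\bb$ and starting in $D$ at time $0$ leaves $D$ by time $S$. Then $\PP(\tau>uS)\le C\exp(-cu^{(1-H)/(2-H)})$ for all $u\ge0$, with $c,C$ depending only on $H$.
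\end{lemma}

\begin{proof}
Take $m=\lfloor R^{1-H}\rfloor$ translates of this event, spaced by $2RS$. Iterating \eqref{eq:dec2}, they all fail with probability at most $\exp(-\log2\sum_{i=1}^m(1+\varrho)^{-i})\le e^{-cm}$. If one of them occurs, then $\tau\le2mRS$.
\end{proof}

\section{Instantons and the Arrhenius law}\label{sec:arr}

\subsection{Incidents}
Choose a Euclidean norm in which the linearized flow at $o$ is contracting, and let $U$ be a small open ball around $o$ for this norm. For a small $\delta_0>0$, call the cell $[k,k+1]$ \emph{quiet} if $\|\bw\|_k\le\delta_0$, and \emph{loud} otherwise. By (R4) we have:
\begin{itemize}
\item[(S)] If all cells meeting $[a,b]$ are quiet, then solutions with $y_a,y_a'\in\bar U$ stay in a fixed compact subset of $D$ on $[a,b]$, lie in $U$ on $[a+1,b]$, and satisfy $|y_t-y'_t|\le Ce^{-c(t-a)}|y_a-y_a'|$.
\end{itemize}
Let $l\in\bch$. By (S) and Lemma~\ref{lem:count}, exactly one solution driven by $l$ lies in $\bar U$ at all sufficiently negative times, and it tends to $o$ at $-\infty$. This is $x^l$. Likewise, a solution driven by $l$ that visits $\bar U$ at arbitrarily large times tends to $o$ at $+\infty$.

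Fix an integer $T\ge1$. A solution $y$ has an \emph{incident} at time $t$ if $y_t\notin D$, or if $y$ avoids $U$ throughout $[t-T,t]$. Let $\ci_T$ be the set of drivers for which there are $t\in[0,1]$ and a solution $y:[-T^2,t]\to\bar D$ that meets $\bar U$ in every subinterval of length $T$ and has an incident at $t$. This is a closed set of rough paths on $[-T^2,1]$. By definition,
\begin{equation}\label{eq:inc}
\begin{gathered}
\text{if a solution has an incident at $\sigma$ and none in $[\sigma-T^2-1,\sigma)$,}\\
\text{then }\theta_{\lfloor\sigma\rfloor}\bw\in\ci_T .
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:cpt}
We have $0<\ce<\infty$, and instantons exist. Given $\eta>0$, the following holds for all large $T$: every $l\in\bch\cap\ci_T$ with $\frac12\|l\|^2\le\ce+1/T$ is within distance $\eta$ of an instanton. If $h$ is the only instanton up to shifts, then $\|\theta_tl-h\|\le\eta$ for some $|t|\le2T^2$.
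\end{lemma}

\begin{proof}
Controls of small norm are safe by (S), so $\ce>0$. By ellipticity a smooth control steers $o$ to $\partial D$, so $\ce<\infty$.

Let $T_j\to\infty$, and let $l_j\in\ci_{T_j}$ satisfy $\frac12\|l_j\|^2\le\ce+1/T_j$. Denote the corresponding solutions by $y_j$. By Lemma~\ref{lem:count} the number of loud cells of $l_j$ is bounded. So for large $j$ the interval $[-T_j^2,0]$ contains a quiet stretch of length $3T_j$. In its first third, $y_j$ visits $\bar U$, say at time $a_j$.

Along a subsequence, the loud cells after $a_j$ form a fixed number of groups of bounded diameter, whose distances from each other and from $a_j$ tend to infinity. Shift the beginning of the first group to time $0$. Along a further subsequence, the shifted controls converge weakly to some $l$. By (R2), (R4) and (S), the shifted solutions converge locally uniformly to $x^l$.

If $l$ is safe, then $y_j$ stays in $D$, returns to $U$ after a bounded time, and remains there until the next group. In this case we repeat the argument with the next group. Since $y_j$ has an incident in $[0,1]$ and $T_j\to\infty$, some group beginning in $[-T_j^2,1]$ has a limit $l$ that is not safe. Then
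\[
\ce\le\tfrac12\|l\|^2\le\liminf\tfrac12\|l_j\|^2\le\limsup\tfrac12\|l_j\|^2\le\ce .
\]
So $l$ is an instanton, and the convergence is strong. The last two assertions follow by contradiction.

For existence, apply the same argument to a minimizing sequence of unsafe controls, with $y_j=x^{l_j}$. If all the groups had safe limits, $l_j$ would be safe for large $j$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:arr}}
By Lemma~\ref{lem:cpt} and (R3), for large $T$ and small $\ep$ we have $\PP(\ep\bb\in\ci_T)\le e^{-(\ce-\eta/2)/\ep^2}$. There is a fixed $t_1$ such that, with probability tending to one, $X$ stays in $D$ until $t_1$ and lies in $U$ on $[t_1-3T^2,t_1]$. The first incident after $t_1$ then occurs no later than $\tau$. A union bound using \eqref{eq:inc} gives the lower bound on $\tau$.

Now assume that $o$ attracts $\bar D$. A path $x^l$ that stays in $\bar D$ then converges to $o$, since $|l|_k\to0$. So the path of an instanton reaches $\partial D$, say at time $0$. By ellipticity, a small change of the control on $[-1,0]$ gives an $l$ with $\frac12\|l\|^2<\ce+\eta$ and $x^l_0\notin\bar D$.

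Let $S$ be large. Every solution driven by $l$ and started in $\bar D$ at time $-S$ enters $U$ within a bounded time. By (S) it is close to $x^l_0$ at time $0$. Hence the event $A$ that all solutions started in $\bar D$ at time $-S$ leave $D$ by time $0$ contains a neighborhood of $l$. By (R3), $\PP(A)\ge e^{-(\ce+\eta)/\ep^2}$ for small $\ep$, and clearly $\PP(A)\to0$.

Take $\lceil1/\PP(A)\rceil$ translates of $A$ spaced by $2RS$, with $R=\ep^{-2/(1-H)}$. In \eqref{eq:agg} with $N_j=\{j\}$ we have $b_1\to0$ and $b_2=0$, while $b_3\to0$ by \eqref{eq:dec1}. So one of the translates occurs with probability at least $1/2$. Lemma~\ref{lem:tail} yields $\EE\tau\le e^{(\ce+2\eta)/\ep^2}$ for small $\ep$. Together with the lower bound, this proves the theorem.\qed

\section{Analysis near the instanton}\label{sec:local}

From now on Hypothesis~\ref{hyp:shape} is in force.

\subsection{The functional $\Phi$}
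Let $\phi_k(y,\bw)$ be the value at time $k+1$ of the solution driven by $\bw+h$ that starts from $y$ at time $k$. Normalize $\bw$, and regard its size as a parameter of the vector fields. Then (R4) gives, uniformly in $k$,
\begin{equation}\label{eq:phi}
|\partial_y^i\partial_r^j\phi_k(y,r\bw)|\le C\|\bw\|_k^j\qquad\text{if }r\|\bw\|_k\le1,\quad1\le i+j\le4 .
\end{equation}
The matrices $A_k=\partial_y\phi_k(\gamma_k,0)$ tend to $e^{DV_0(o)}$ as $k\to-\infty$. As $k\to+\infty$, they tend to $e^{DV_0(o)}$ in case (a) and to $e^{DV_0(z)}$ in case (b). We consider the following system for a sequence $(y_k)_{k\in\mathbb Z}$ and a number $\Phi$.

In case (a), with a constant $\mu\ne0$ to be chosen, we put $\psi_0=\mu\nabla f(\gamma_0)$ and require
\begin{equation}\label{eq:sysa}
y_{k+1}=\phi_k(y_k,\bw),\qquad\Phi=\mu f(y_0).
\end{equation}
In case (b), the recursion $\eta_{k+1}=A_k\eta_k$ has an exponential dichotomy on $k\ge0$, by the roughness theorem for dichotomies \cite{Pa}. The initial values of its decaying solutions form a hyperplane $\psi_0^\perp$. We choose a vector $e$ with $\psi_0\cdot e=1$ and require
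\begin{equation}\label{eq:sysb}
y_{k+1}=\phi_k(y_k,\bw)-\1_{\{k=-1\}}\Phi\,e .
\end{equation}
Thus $\Phi$ is the jump needed to connect an orbit coming from $o$ to an orbit staying near $z$.

Let $J_{t,s}$ be the Jacobian of the flow driven by $h$ along $\gamma$. Set $\psi_t=J_{0,t}^*\psi_0$, except that in case (a) we set $\psi_t=0$ for $t>0$. Put
\[
g_t=V(\gamma_t)^*\psi_t .
\]
The functions $\psi$ and $g$, and their $q$-variations on cells, decay exponentially at $\pm\infty$. By ellipticity $g_0\ne0$. For a small $a>0$, define
\[
N(\bw)=\sup_ke^{-a|k|}\|\bw\|_k,\qquad\zeta(\bw)=\int_\R g\cdot dw ,
\]
the latter being a Young integral. By (R1), $N(\bb)$ has a Gaussian tail.

\begin{lemma}\label{lem:lin}
If $\sup_k\|\bw\|_k$ is small, the system has a unique solution close to $((\gamma_k),0)$, and $\sup_k|y_k-\gamma_k|+|\Phi|\le C\sup_k\|\bw\|_k$. The map $l\mapsto\Phi(l)$ is smooth near $0$ for the norm $\sup_k|l|_k$. There is a continuous functional $Q$ on $\{N<\infty\}$, homogeneous of degree two, such that
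\begin{gather}
|\Phi(\bw)-\zeta(\bw)-Q(\bw)|\le CN(\bw)^3,\qquad|Q(\bw)|\le CN(\bw)^2,\label{eq:taylor}\\
|Q(\bw+l)-Q(\bw)|\le C\big(N(\bw)+N(l)\big)N(l).\label{eq:Qlip}
\end{gather}
Freezing $\bw$ outside $[-L,L]$ changes $\zeta$ and $Q$ by at most $Ce^{-aL}(N(\bw)+N(\bw)^2)$.
\end{lemma}

\begin{proof}
Let $\ell_b^\infty$ be the space of sequences that are $O(e^{b|k|})$. We first solve the linearized system with a forcing $(u_k)\in\ell^\infty_b$, where $0\le b\le4a$.

In case (a), the products $A_{k-1}\cdots A_j$ are $O(e^{-c(k-j)})$, and Duhamel's formula gives the unique solution in $\ell_b^\infty$. In case (b), the same formula solves the system on negative times. By the dichotomy, the admissible initial values for positive times form an affine hyperplane parallel to $\psi_0^\perp$, and exactly one jump along $e$ reaches it. In both cases the solution operator is bounded on $\ell_b^\infty$ if $a$ is small, and the scalar unknown equals $\sum_k\psi_{k+1}\cdot u_k$.

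By \eqref{eq:phi}, the linearization at any nearby point differs from this one by a small multiplication operator. So it is uniformly invertible on the same spaces. The implicit function theorem in $\ell_0^\infty$ gives the solution and its smoothness.

Replace $\bw$ by $r\bw$ and differentiate the system $j\le3$ times in $r\in[0,1]$. By \eqref{eq:phi} and induction, $\partial_r^j(y,\Phi)$ has norm at most $CN(\bw)^j$ in $\ell^\infty_{ja}\times\R$. At $r=0$ the first derivative of $\Phi$ is
\[
\sum_k\psi_{k+1}\cdot\int_k^{k+1}J_{k+1,s}V(\gamma_s)\,dw_s=\zeta(\bw).
\]
We call the second derivative $2Q(\bw)$, and Taylor's formula gives \eqref{eq:taylor}.

These two derivatives solve linear systems that make sense whenever $N(\bw)<\infty$, and which depend continuously on $\bw$. A change of $\bw$ outside $[-L,L]$, estimated with $a$ added to the weight, gives the last assertion. Finally, the same differentiation with two parameters shows that $Q(r\bw+r'l)$ is a quadratic form in $(r,r')$, with coefficients bounded by constant multiples of $N(\bw)^2$, $N(\bw)N(l)$ and $N(l)^2$. This proves \eqref{eq:Qlip}.
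\end{proof}

If $l\in\bch$ is small and $\Phi(l)=0$, then $y_k=x^{h+l}_k$, and $h+l$ is not safe. So $h$ minimizes the energy on this hypersurface. The differential $\zeta$ of $\Phi$ at $0$ does not vanish, because $g\not\equiv0$. By Lagrange's rule we can, and do, normalize $\psi_0$ so that
\begin{equation}\label{eq:lagr}
\zeta(l)=\langle h,l\rangle\qquad(l\in\bch).
\end{equation}
For small $r>0$, the control $(1-r)h$ is safe and $\Phi(-rh)<0$. In case (a) this forces $\mu>0$. The second order condition for a minimum reads
\begin{equation}\label{eq:hess}
\|l\|^2-2Q(l)\ge0\qquad(l\perp h).
\end{equation}

\subsection{Time shifts of the instanton}
Put
\[
\zeta_s(\bw)=\zeta(\theta_s\bw),\qquad l_s=\theta_sh-h,\qquad v(s)=\|l_s\|^2 .
\]
By \eqref{eq:lagr}, $\zeta_s(\bb)$ is a stationary Gaussian process with variance $\|h\|^2=2\ce$ and variogram $v$. Also $\zeta_s(h)=2\ce-v(s)/2$. Since the shifts tend weakly to zero, $\inf_{|s|\ge s_1}v(s)>0$ for every $s_1>0$.

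\begin{lemma}\label{lem:reg}
In case (a), as $s\to0$,
\[
\|\zeta_s(\bb)-\zeta(\bb)-g_0\cdot B_s\|_{L^2}=o(|s|^H),\quad v(s)\sim|g_0|^2|s|^{2H},\quad N(l_s)=o(\sqrt{v(s)}).
\]
In case (b), the maps $s\mapsto\theta_sh$ and $s\mapsto\zeta_s(\bw)$ are smooth. On $[-1,1]$, the first two derivatives of the latter are bounded by $CN(\bw)$. Moreover $\partial h\ne0$, $\partial h\perp h$, and $\partial h$ is a null vector of the form \eqref{eq:hess}.
\end{lemma}

\begin{proof}
Let $\mathsf k(r)=H\operatorname{sgn}(r)|r|^{2H-1}$. Since $h_t=\EE[B_t\zeta(\bb)]$, we have
\begin{equation}\label{eq:conv}
h_t=(\mathsf k*g)(t)-(\mathsf k*g)(0).
\end{equation}

\emph{Case (a).} If $H\ge1/2$, then \eqref{eq:conv} shows that $\dot h$ is bounded. If $H<1/2$, then
\[
\dot h_t=H(2H-1)\int(g_{t-r}-g_t)|r|^{2H-2}dr .
\]
The $q$-variation bounds give $\|g_{\cdot-r}-g\|_{L^1}\le C\min(1,|r|^{1/q})$. Since $1/q>1-2H$, it follows that $\dot h\in L^1$. In all cases $\gamma$, $\psi$ and $g$ are absolutely continuous on $(-\infty,0]$, and $\dot g$ is integrable there against some $e^{c|t|}$. An integration by parts gives
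\[
\zeta_s(\bb)-\zeta(\bb)-g_0\cdot B_s=-\int_{-\infty}^0B_{t,t+s}\cdot\dot g_t\,dt .
\]
The correlation of $B_{t,t+s}$ and $B_{t',t'+s}$ tends to zero for $t\ne t'$. So the variance of this integral is $o(|s|^{2H})$ by dominated convergence, and the first two claims follow. Next, $B_s/|s|^H\to0$ weakly in $L^2$, hence $l_s/\|l_s\|\to0$ weakly in $\bch$. The third claim follows from the compactness in (R2).

\emph{Case (b).} Here $g$ has no jump. By (R2), its $H$-H\"older norms on cells decay exponentially. Convolution with $\mathsf k$ raises non-integer H\"older exponents by $2H$, and the equations for $\gamma$ and $\psi$ transfer the H\"older regularity of $h$ to $g$. Iterating, we find that $g$ is smooth, with exponentially decaying derivatives. This gives the smoothness and the bounds.

The vector $\partial h$ is nonzero because $v\not\equiv0$, and it is orthogonal to $h$ because the shifts are unitary. Finally $\Phi(l_s)=0$ for small $s$, since $\gamma_{s+\cdot}$ solves \eqref{eq:sysb} with no jump. Differentiating twice gives $2Q(\partial h)=-\langle h,\partial^2h\rangle=\|\partial h\|^2$.
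\end{proof}

By (R1), $Q(\bb)$ is a limit in probability of quadratic forms in finitely many increments. So it is the sum of a constant and an element of the second Wiener chaos. Its kernel is the Hessian $2Q$ on $\bch$, because $Q(l)$ is the coefficient of $r^2$ in $Q(\bb+rl)$. Hence $\mathsf A$ is Hilbert--Schmidt, and
\[
Q(\bb^\ct)=\EE Q(\bb^\ct)+\frac12\sum_ja_j(\xi_j^2-1),
\]
where the $a_j$ are the eigenvalues of $\mathsf A$ and the $\xi_j$ are independent standard normal variables. Under Hypothesis~\ref{hyp:nondeg} we have $\sup_ja_j<1$. This gives the second equality in \eqref{eq:Z}, and
\begin{equation}\label{eq:beta0}
\EE\,e^{\beta_0Q(\bb^\ct)}<\infty\quad\text{for some }\beta_0>1 .
\end{equation}

Let $\bb^\circ=\bb-\zeta(\bb)h/\|h\|^2$, which is independent of $\zeta(\bb)$. In case (a), $\bb^\circ=\bb^\ct$. In case (b), the variable $\chi=\partial_s\zeta_s(\bb)|_{s=0}/\|\partial h\|$ is, up to sign, the coordinate of $B$ along $\partial h$. It is independent of $\zeta(\bb)$ and $\bb^\ct$. Since $\partial h$ is a null vector of the nonnegative form \eqref{eq:hess},
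\begin{equation}\label{eq:zero}
Q(\bb^\circ)=Q(\bb^\ct)+\chi^2/2 .
\end{equation}

\subsection{Outcome of an attempt}
Set $L=\lceil1/\ep\rceil$, $K=4+2/(1-H)$, and
\[
G(\delta)=\{\bw:\ \|\bw\|_k\le\delta(1+L^{-K}|k|)\text{ for all }k\in\mathbb Z\}.
\]
By (R1),
\begin{equation}\label{eq:Gc}
\PP(\ep\bb\notin G(\delta))\le CL^Ke^{-c\delta^2/\ep^2}.
\end{equation}
On $G(\delta)$ we have $N\le C\delta$, and $|\zeta_s|\le C\delta$ for $|s|\le L^K$. For $\bw\in G(\delta)$, we let $\Phi(\bw)$ denote the value of $\Phi$ at the path frozen outside $[-L,L]$. Then \eqref{eq:taylor} holds with an additional error $Ce^{-aL}$.

Put $\bw^s=\theta_s\bw+l_s$, so that $\theta_s(\bw+h)=\bw^s+h$. For a small $s_0>0$, define
\[
\Xi(\bw)=\sup_{|s|\le s_0}\Phi(\bw^s)\ \text{ in case (a)},\qquad\Xi(\bw)=\Phi(\bw)\ \text{ in case (b)}.
\]

\begin{lemma}\label{lem:pass}
Let $s_0$, then $\delta$, then $\ep$ be small enough. Let $\bw\in G(\delta)$, and let $X$ be a solution driven by $\bw+h$ that lies in $\bar U$ at some time $t_1\in[-L^K,-L]$.
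\begin{itemize}
\item[(i)] If $\Xi(\bw)>\ep^3$, then $X$ leaves $D$ before time $L$.
\item[(ii)] If $\Xi(\bw)<-\ep^3$, then $X$ stays in $D$ on $[t_1,L^K]$ and lies in $U$ on $[L,L^K]$.
\end{itemize}
\end{lemma}

\begin{proof}
There is a fixed $m$ such that, for $m\le|t|\le L^K$, the cells of $\bw+h$ are quiet. We may also assume that $\gamma_t$ lies in a compact subset of $U$ for $t\le-m$, and in case (a) for $t\ge m$ as well. By (S), $|X_{-m}-y_{-m}|\le Ce^{-cL}$, where $(y_k)$ is the sequence of Lemma~\ref{lem:lin}. By (R4), $X$ is within $C\delta$ of $\gamma$ on $[-m,m]$.

\emph{Case (a).} We get $\mu f(X_0)=\Phi(\bw)+O(e^{-cL})$. Applying this to the shifted drivers gives $\mu f(X_s)=\Phi(\bw^s)+O(e^{-cL})$ for $|s|\le s_0$. For $s_0\le|s|\le m$, the point $X_s$ is in $D$ if $\delta$ is small, and $X_m\in U$. Both claims follow, using (S) after time $m$.

\emph{Case (b).} Let $d_k=X_k-y_k$ for $0\le k\le L$. Then
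\[
d_0=\Phi e+O(e^{-cL}),\qquad d_{k+1}=\big(A_k+O(\delta+|d_k|)\big)d_k,\qquad\ep^3<|\Phi|\le C\delta .
\]
Take $\R e$ as the unstable space of the dichotomy at time $0$. The normalized images $e_k$ of $e$ converge to an unstable eigenvector $e_\infty$ of $DV_0(z)$.

Fix narrow cones around the $e_k$, in norms adapted to the dichotomy, and then fix a small $\rho\gg\delta$. As long as $|d_k|\le\rho$, the vector $d_k$ stays in the cone around $\operatorname{sgn}(\Phi)e_k$, and its unstable component grows geometrically. Meanwhile $X$ stays in $D$. The first time $k_*$ at which $|d_k|>\rho$ therefore satisfies
\[
c\log(\rho/\delta)-C\le k_*\le C\log(1/\ep).
\]
For small $\delta$, it follows that $X_{k_*}-z$ has length between $\rho/2$ and $C\rho$, and makes a small angle with $\operatorname{sgn}(\Phi)e_\infty$.

If $\rho$ is small, the points of this kind form two compact sets, one on each side of the local stable manifold of $z$. Their $V_0$-orbits follow the corresponding unstable branch. So within a bounded time, the orbits from one set leave $\bar D$, and those from the other enter $U$ without leaving $D$. The same holds for $X$, because $\bw+h$ is uniformly small on $[k_*,L^K]$ when $\delta$ is small.

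It remains to identify the signs. The argument above also applies to the unfrozen perturbation $-rh$ and the solution $x^{(1-r)h}$, for which $d_0=\Phi e$ exactly. This control is safe and has $\Phi<0$. So negative values of $\Phi$ correspond to the branch that returns to $o$.
\end{proof}

\section{Laplace asymptotics}\label{sec:laplace}

We now also assume Hypothesis~\ref{hyp:nondeg}. Write $\omega=\ep\bb$, and define the stationary events and weights
\[
G_t(\delta)=\{\theta_t\omega-h\in G(\delta)\},\qquad
\mathsf w_t=\frac{e^{\zeta_t(\omega)/\ep^2}}{\int_{t-1}^{t+1}e^{\zeta_s(\omega)/\ep^2}ds}.
\]
On $G_t(\delta)$ we put $\Xi_t=\Xi(\theta_t\omega-h)$. The weight $\mathsf w$ will give total mass about one to each attempt, so the next quantity is the rate of successful attempts.

\begin{proposition}\label{prop:lap}
If $s_0$ is small, then for every sufficiently small $\delta>0$ and both choices of sign,
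\[
\Lambda:=\EE\big[\mathsf w_0;\ G_0(\delta),\ \Xi_0>\pm\ep^3\big]\sim\lambda_\ep\qquad(\ep\to0).
\]
\end{proposition}

\begin{proof}
In this proof $\zeta$, $\zeta_s$ and $N$ are evaluated at $\bb$. A superscript $\circ$ means that $\bb$ is replaced by $\bb^\circ$.

\emph{Step 1: Change of measure.} Let $t_\ep=\ep^{1/H}$ in case (a), and $t_\ep=\ep/\|\partial h\|$ in case (b). Set
\[
Z_s=\frac{\zeta_s-\zeta}{\ep}-\frac{v(s)}{2\ep^2},\qquad\cd=\frac1{t_\ep}\int_{-1}^1e^{Z_s}ds .
\]
The substitution $\omega\to\ep\bb+h$ produces the Cameron--Martin density $e^{-\zeta/\ep-\ce/\ep^2}$, and turns $\mathsf w_0$ into $1/(t_\ep\cd)$. Conditioning on $\zeta=\ep y$, we obtain
\begin{equation}\label{eq:Lam}
\Lambda=\frac{\ep\,e^{-\ce/\ep^2}}{t_\ep\sqrt{2\pi}\,\|h\|}\int_\R e^{-\ep^2y^2/(2\|h\|^2)}F_\ep(y)\,dy,
\end{equation}
where
\[
F_\ep(y)=e^{-y}\,\EE\big[\cd^{-1};\ \ep\bb\in G(\delta),\ \Xi(\ep\bb)>\pm\ep^3\big]
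\]
is computed with $\bb=\bb^\circ+\ep yh/\|h\|^2$. With this substitution, $N\le C(N^\circ+\ep|y|)$, and by \eqref{eq:Qlip},
\begin{equation}\label{eq:cond}
Z_s=Z_s^\circ-\frac{y\,v(s)}{2\|h\|^2},\qquad|Q(\theta_s\bb)-Q(\theta_s\bb^\circ)|\le C\ep|y|(N^\circ+\ep|y|).
\end{equation}
On the event $\{\ep\bb\in G(\delta)\}$ we have $\ep N^\circ+\ep^2|y|\le C\delta$.

\emph{Step 2: Expansion of $\Xi$.} For $\bw=\ep\bb$ we have $\zeta(\bw^s)=\ep\zeta_s-v(s)/2=\ep^2(y+Z_s)$. Let $|s|\le s_0$ in case (a), and $s=0$ in case (b). Lemmas~\ref{lem:lin} and~\ref{lem:reg} give
\begin{equation}\label{eq:exp}
\big|\ep^{-2}\Phi(\bw^s)-y-Z_s-Q(\theta_s\bb)\big|\le C\ep N^3+\varkappa(s)\Big(N^2+\frac{v(s)}{\ep^2}\Big)+C\ep^{-2}e^{-aL},
\end{equation}
where $\varkappa(s)\to0$ as $s\to0$ and $\varkappa(0)=0$. For $\kappa\in(0,1/4)$, define in case (a)
\[
M_\kappa=\max_{|s|\le s_0}\Big(Z_s^\circ+\frac{\kappa v(s)}{\ep^2}\Big),\qquad\Delta=\max_{|s|\le s_0}|Q(\theta_s\bb^\circ)-Q(\bb^\circ)|,
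\]
and put $M_\kappa=\Delta=0$ in case (b). Let
\[
\Theta=Q(\bb^\circ)+\Delta+M_\kappa+\kappa(N^\circ)^2+1,\qquad\cd'=\frac1{t_\ep}\int_{-2s_0}^{2s_0}e^{Z^\circ_s}ds .
\]
Given $\kappa$, take $s_0$ and then $\delta$ small. By \eqref{eq:cond} and \eqref{eq:exp}, on the event defining $F_\ep(y)$ we have
\begin{equation}\label{eq:dom}
y+\kappa|y|\ge-\Theta,\qquad\cd\ge e^{-\kappa|y|}\cd' .
\end{equation}

\emph{Step 3: A moment bound.} We claim that there is $\beta>1$ such that, if $\kappa$, then $s_0$, then $\delta$ are small,
\begin{equation}\label{eq:key}
\limsup_{\ep\to0}\ \EE\big[e^{\beta\Theta}/\cd';\ \ep N^\circ\le C\delta\big]<\infty .
\end{equation}
We also claim that all negative moments of $\cd'$ are bounded.

In case (b), Lemma~\ref{lem:reg} gives
\begin{equation}\label{eq:Zb}
Z^\circ_{t_\ep u}=u\chi-u^2/2+O(\ep N^\circ u^2+\ep|u|^3),\qquad|\chi|\le CN^\circ .
\end{equation}
Integrating over $|u|\le1$ bounds the negative moments. Integrating over $|u-\chi|\le1$ gives $\cd'\ge c\exp(\chi^2/2-C\delta(N^\circ)^2)$ when $\ep N^\circ\le C\delta$. By \eqref{eq:zero}, we then have
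\[
e^{\beta\Theta}/\cd'\le C\exp\big(\beta Q(\bb^\ct)+C(\beta-1+\kappa+\delta)(N^\circ)^2\big).
\]
So \eqref{eq:key} follows from \eqref{eq:beta0} and H\"older's inequality.

In case (a), write $Z^\circ_{t_\ep u}=W(u)-\varsigma(u)^2/2$, where $\varsigma(u)^2=v(t_\ep u)/\ep^2$ and $|t_\ep u|\le1$. The process $W$ is centered Gaussian, and $W(0)=0$. By Lemma~\ref{lem:reg}, uniformly in $\ep$,
\[
\varsigma(u)\asymp|u|^H,\qquad\|W(u)-W(u')\|_{L^2}+|\varsigma(u)-\varsigma(u')|\le C|u-u'|^H .
\]
By Gaussian concentration, the oscillation of $W$ on each unit interval $I_j=[j,j+1]$ has a uniformly Gaussian tail. This bounds the negative moments of $\cd'$, and it gives
\begin{equation}\label{eq:far}
\PP\Big(\sup_{I_j}\,(W-\varsigma^2/8)\ge0\Big)\le Ce^{-c|j|^{2H}} .
\end{equation}
Since $M_\kappa\ge0$, the maximum defining $M_\kappa$ is attained in $I_j$ with probability at most $Ce^{-c|j|^{2H}}$. On that event, we bound $\cd'$ from below by the contribution of $I_j$ and obtain
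\[
\frac{e^{\beta M_\kappa}}{\cd'}\le\exp\Big((\beta-1)\sup_{I_j}|W|+\operatorname{osc}_{I_j}W+C\kappa|j|^{2H}+C(1+|j|^H)\Big).
\]
Apply the Cauchy--Schwarz inequality and sum over $j$. For any given $m$, this shows that $e^{\beta M_\kappa}/\cd'$ is bounded in $L^m$ once $\beta-1$ and $\kappa$ are small.

Also $e^{\beta\kappa(N^\circ)^2}\in L^m$ for small $\kappa$. Next, $\Delta$ is the supremum norm of a continuous process in a Gaussian chaos of degree two, so $\|\Delta\|_{L^r}\le r\|\Delta\|_{L^2}$ for $r\ge2$, by hypercontractivity. Moreover $\|\Delta\|_{L^2}\to0$ as $s_0\to0$, by dominated convergence. Hence $e^{\beta\Delta}\in L^m$ for small $s_0$. Choose first $m$ with $\beta_0^{-1/2}+3/m\le1$, and then $\beta\le\sqrt{\beta_0}$ close to one. Now \eqref{eq:key} follows from \eqref{eq:beta0} and H\"older's inequality.

Finally, decrease $\kappa$ so that $\beta(1-\kappa)>1+\kappa$. By \eqref{eq:dom}, $F_\ep(y)\le Ce^{-(1-\kappa)y}$ for $y\ge0$. By \eqref{eq:dom}, \eqref{eq:key} and Markov's inequality,
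\[
F_\ep(y)\le Ce^{(1+\kappa)|y|-\beta(1-\kappa)|y|}\qquad\text{for }y<0 .
\]
So dominated convergence applies in \eqref{eq:Lam}.

\emph{Step 4: The limit.} Fix $y$. The event $\{\ep\bb\in G(\delta)\}$ has probability tending to one, and $\cd^{-1}$ is uniformly integrable.

In case (b), \eqref{eq:exp} gives $\ep^{-2}\Xi\to y+Q(\bb^\circ)$. By \eqref{eq:Zb}, $\cd\to\sqrt{2\pi}\,e^{\chi^2/2}$; the integral is dominated because $Z^\circ_{t_\ep u}\le CN^\circ|u|-cu^2$. Using \eqref{eq:zero}, we get
\[
\int F_\ep(y)\,dy\longrightarrow\EE\Big[\frac{e^{Q(\bb^\circ)}}{\sqrt{2\pi}\,e^{\chi^2/2}}\Big]=\frac{\cz}{\sqrt{2\pi}} .
\]

In case (a), Lemma~\ref{lem:reg} shows that $W$ converges in law, locally uniformly, to $|g_0|\tilde B$, where $\tilde B$ is a scalar fractional Brownian motion. Each $W(u)$ tends weakly to zero in $L^2$. So the convergence is joint with $\bb^\circ$, and $\tilde B$ is independent of $\bb^\circ$.

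Put $\tilde Z_u=|g_0|\tilde B_u-|g_0|^2|u|^{2H}/2$. By \eqref{eq:far}, large values of $|u|$ are negligible both in $\cd$ and in the supremum defining $\Xi$. For bounded $u$ the error in \eqref{eq:exp} tends to zero. Hence $(\ep^{-2}\Xi,\cd)$ converges in law to $(y+Q(\bb^\circ)+\sup\tilde Z,\int e^{\tilde Z_u}du)$. The first coordinate has no atom at $0$, except for countably many $y$. Therefore, by scaling in \eqref{eq:pick},
\[
\int F_\ep(y)\,dy\longrightarrow\cz\,\EE\bigg[\frac{e^{\sup\tilde Z}}{\int e^{\tilde Z_u}du}\bigg]=\cz\,\mathcal P_{2H}\Big(\frac{|g_0|^2}2\Big)^{\frac1{2H}}.
\]
Inserting these limits in \eqref{eq:Lam} gives \eqref{eq:rate}.
\end{proof}

\section{The limit law of the exit time}\label{sec:poisson}

\subsection{Peaks}
Fix $s_0$ and $\delta$ so that Lemma~\ref{lem:pass} and Proposition~\ref{prop:lap} apply. Choose $s_1\in(0,1/2)$ small, and then $\delta'<\delta$ small. We call a time $t$ a \emph{peak} if $G_t(\delta')$ occurs. At a peak $t$,
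\begin{equation}\label{eq:peak}
\zeta_{t+s}(\omega)=2\ce-v(s)/2+O(\delta')\qquad\text{for }|s|\le L^K .
\end{equation}
With these choices, the following properties hold.
\begin{itemize}
\item[(P1)] If $t$ is a peak and $|t'-t|\le s_1$, then $G_{t'}(\delta)$ occurs.
\item[(P2)] Two peaks at distance at most $L^K$ are at distance at most $1$.
\item[(P3)] If $t$ is a peak, then $\int_{t-s_1}^{t+s_1}\mathsf w_{t'}dt'\ge1-o(1)$, with a deterministic error. On any interval of length one, the integral of $\mathsf w$ is at most $1$.
\end{itemize}
Indeed, (P1) follows from (R2) and the continuity of $v$. Property (P2) and the first part of (P3) follow from \eqref{eq:peak} when $\delta'$ is small compared with $\inf_{|s|\ge s_1}v(s)$. The second part of (P3) is immediate from the definition of $\mathsf w$.

\begin{lemma}\label{lem:loc}
There are $T$ and $c>0$ such that, for small $\ep$,
\[
\PP\big(\omega\in\ci_T\text{ and there is no peak in }[-2T^2,2T^2]\big)\le e^{-(\ce+c)/\ep^2}.
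\]
\end{lemma}

\begin{proof}
Let $\eta>0$, and take $T$ from Lemma~\ref{lem:cpt}. Choose a finite linear combination $\xi$ of increments with $\|\xi(B)-\zeta(\bb)\|_{L^2}\le\eta$. Choose finitely many $t_i\in[-2T^2,2T^2]$ such that each $\theta_{-t}h$ with $|t|\le2T^2$ is within $\eta$ of some $\theta_{-t_i}h$.

By Lemma~\ref{lem:cpt}, every $l\in\ci_T$ with energy at most $\ce+1/T$ satisfies $\xi(\theta_{t_i}l)>2\ce-C\eta$ for some $i$. So by (R3), the closed event
\[
\{\omega\in\ci_T\}\cap\bigcap_i\{\xi(\theta_{t_i}\omega)\le2\ce-C\eta\}
\]
has probability at most $e^{-(\ce+1/(2T))/\ep^2}$. On the other hand, the Cameron--Martin formula and the Cauchy--Schwarz inequality give
\begin{align*}
\PP\big(\xi(\omega)>2\ce-C\eta,\ G_0(\delta')^c\big)
&\le e^{-(\ce-C'\eta)/\ep^2}\,\EE\big[e^{(\xi(B)-\zeta(\bb))/\ep};\ \ep\bb\notin G(\delta')\big]\\
&\le e^{-(\ce-C'\eta-\eta^2)/\ep^2}\,\PP(\ep\bb\notin G(\delta'))^{1/2}.
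\end{align*}
By \eqref{eq:Gc} and stationarity, it suffices to take $\eta$ small compared with $\delta'^2$.
\end{proof}

We fix this $T$. Call an integer $k$ \emph{exceptional} if $\theta_k\omega$ belongs to the event of Lemma~\ref{lem:loc}. By \eqref{eq:inc}, an incident at time $\sigma$ that follows a period of length $3L$ without incidents lies within $2T^2+1$ of a peak, unless $\lfloor\sigma\rfloor$ is exceptional.

Call a peak $t$ \emph{fatal} if $\Xi_t>\ep^3$. Call it \emph{harmless} if $\Xi_{t'}<-\ep^3$ for some $t'$ with $|t'-t|\le s_1$. Lemma~\ref{lem:pass}, applied to the solution started from $o$ at time $t-2L$, shows that a fatal peak is not harmless. For an interval $I$, let $E^-(I)$ be the event that $I$ contains a fatal peak, and $E^+(I)$ the event that it contains a peak that is not harmless.

\begin{lemma}\label{lem:block}
If $|I|\to\infty$ and $|I|\le L^K$, then $\PP(E^-(I))\sim\PP(E^+(I))\sim\lambda_\ep|I|$.
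\end{lemma}

\begin{proof}
Let $I'$ be the $1$-neighborhood of $I$. By (P1)--(P3),
\begin{align*}
\int_I\mathsf w_t\1_{\{G_t(\delta'),\ \Xi_t>\ep^3\}}dt&\le\1_{E^-(I)}\le\1_{E^+(I)}\\
&\le(1+o(1))\int_{I'}\mathsf w_t\1_{\{G_t(\delta),\ \Xi_t\ge-\ep^3\}}dt .
\end{align*}
Take expectations, and apply Proposition~\ref{prop:lap} with $\delta'$ and with $\delta$. Its proof is unchanged if the inequality for $\Xi_0$ is not strict.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Fix $t>0$. For $0\le j\le t/(\lambda_\ep L^2)$, consider the blocks
\begin{gather*}
I_j=[jL^2,(j+1)L^2],\\
I_j^-=[jL^2+4L,(j+1)L^2-L],\qquad I_j^+=[jL^2,(j+1)L^2+L].
\end{gather*}
Let $A_j$ be the event that the solution started from $o$ at time $jL^2$ has no incident up to time $jL^2+3L$, and leaves $D$ during $I_j$. It depends only on the increments of $B$ in $I_j$.

\emph{Step 1: Probability of $A_j$.} If $I_j^-$ contains a fatal peak, then the first $3L$ cells of $I_j$ are quiet, and $A_j$ occurs by (S) and Lemma~\ref{lem:pass}(i). Conversely, suppose that $A_j$ occurs and that $I_j$ contains no exceptional integer. The first incident is then close to a peak in $I_j^+$. By Lemma~\ref{lem:pass}(ii), this peak is not harmless. Thus
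\begin{equation}\label{eq:sand}
E^-(I_j^-)\subset A_j\subset E^+(I_j^+)\cup\{I_j\text{ contains an exceptional integer}\}.
\end{equation}
By Lemmas~\ref{lem:loc} and~\ref{lem:block}, $\PP(A_j)\sim\lambda_\ep L^2$.

\emph{Step 2: Poisson approximation.} Apply \eqref{eq:agg} with $N_j=\{i:|i-j|\le R\}$ and $R=\lceil\ep^{-2/(1-H)}\rceil$. Note that $RL^2=o(L^K)$. We have $b_1\le CRL^2\lambda_\ep\to0$.

Suppose that $A_i$ and $A_j$ both occur, with $0<|i-j|\le R$. The two first incidents are at distance between $3L$ and $(R+1)L^2$. By (P2), they cannot both be close to peaks. So $I_i\cup I_j$ contains an exceptional integer, and $b_2\le CR\lambda_\ep^{-1}e^{-(\ce+c)/\ep^2}\to0$.

Finally, Lemma~\ref{lem:dec} applies with $\varrho\le C\ep^2$, while $\log(1/\PP(A_j))\le C\ep^{-2}$. So $b_3\to0$ by \eqref{eq:dec1}. We conclude that
\begin{equation}\label{eq:void}
\PP(\text{no $A_j$ occurs})\to e^{-t}.
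\end{equation}

\emph{Step 3: Comparison with $\tau$.} By Lemmas~\ref{lem:loc} and~\ref{lem:block} and by \eqref{eq:sand}, the following statements hold with probability tending to one.
\begin{itemize}
\item The blocks contain no exceptional integer.
\item For each $j$, either all of $E^-(I_j^-)$, $A_j$, $E^+(I_j^+)$ occur, or none does. None of them occurs for $j=0$.
\item $X$ stays in $D$ on $I_0$ and lies in $U$ on $[L,L^2]$.
\end{itemize}
We work on this event. Let $t^+$ be the infimum of the nonnegative peaks that are not harmless.

Consider an incident of $X$ at a time $\sigma\in[L^2,t^+-L]$ within the blocks, preceded by a period of length $3L$ without incidents. It is close to a peak $t_0$, which is harmless. Moreover $X$ visits $U$ during $[\sigma-3L,\sigma-2L]$. By Lemma~\ref{lem:pass}(ii), $X$ stays in $D$, and it lies in $U$ on $[t_0+2L,t_0+L^K-1]$. The next incident after $t_0+2L$ is therefore again preceded by a period of length $3L$ without incidents. By induction, within the blocks $X$ does not leave $D$ before $t^+-L$, and each of its incidents in $[L^2,t^+-L]$ is within $2L$ of a peak.

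If no $A_j$ occurs, then $t^+$ lies at least $L$ beyond the last block, and $X$ stays in $D$ throughout the blocks. Otherwise, let $j$ be the first index for which $A_j$ occurs. There is a fatal peak $t_1\in I_j^-$, and $|t_1-t^+|\le1$ by (P2). Again by (P2), $X$ has no incident in $[t_1-5L,t_1-4L]$, so it visits $U$ there. Lemma~\ref{lem:pass}(i) shows that $\tau\le t_1+L$. Since also $\tau\ge t^+-L$, we have $\tau\in I_j$. As $\lambda_\ep L^2\to0$, relation \eqref{eq:void} gives $\PP(\lambda_\ep\tau>t)\to e^{-t}$.

\emph{Step 4: The mean.} Assume that $o$ attracts $\bar D$, and take $\delta'$ small enough. If $t_1$ is a peak, the driver is uniformly small on $[t_1-2L,t_1-L]$. So every solution lying in $D$ at time $t_1-2L$ enters $U$ during this interval. If $t_1$ is fatal, every such solution then leaves $D$, by Lemma~\ref{lem:pass}(i).

By the previous steps, a fatal peak occurs in $[L^2,1/\lambda_\ep]$ with probability tending to $1-e^{-1}>1/2$. Thus Lemma~\ref{lem:tail} applies with $S=2/\lambda_\ep$. It shows that $\lambda_\ep\tau$ is uniformly integrable, and so $\lambda_\ep\EE\tau\to1$.\qed

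\section{Examples}\label{sec:ex}

\begin{proof}[Proof of Proposition \ref{prop:ex}]
(i) We may suppose that the equation is linear on all of $\R^n$, since only its restriction to a neighborhood of $\bar D$ matters. A control is then unsafe exactly when its path meets $\partial D$. The map $l\mapsto x_0^l-o$ is linear. The least energy of a control with $x^l_0=y$ is $\frac12\langle y-o,\Sigma^{-1}(y-o)\rangle$, and it is attained by a single control.

So there is one instanton $h$ up to shifts. If its path met $\partial D$ at a second time $s$, we would have $\theta_sh=h$, which is impossible. The Hessian of the energy along $\{\Phi=0\}$ is the direct sum of the identity on the kernel of the linear map and the Hessian of the quadratic function on $\partial D$. It is therefore non-degenerate.

(ii) \emph{The reference system.} Take $H=1/2$ and $(V_0,V)=(-\nabla W,I)$. Then
\begin{equation}\label{eq:bog}
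\frac12\int_{-\infty}^t|\dot l|^2=2\big(W(x^l_t)-W(o)\big)+\frac12\int_{-\infty}^t|\dot x^l-\nabla W(x^l)|^2 .
\end{equation}
If $\sup_tW(x^l_t)<W(z)$, then $l$ is safe. Otherwise its energy is at least $2(W(z)-W(o))$. Equality requires that $\dot x^l=\nabla W(x^l)$ until the level $W(z)$ is reached, and that $\dot l=0$ afterwards. If the level is reached in finite time, the path flows back to $o$ and $l$ is safe. So the only instanton path is the time reversal of the unstable branch from $z$ to $o$.

The nearby controls in $\{\Phi=0\}$ correspond to the paths $\gamma+\eta$ with $\eta\in W^{1,2}(\R)$. By \eqref{eq:bog}, the Hessian of the energy is $\int|\dot\eta-\nabla^2W(\gamma)\eta|^2$. Since $\nabla^2W(z)$ has one negative eigenvalue, this vanishes only for $\eta\in\R\dot\gamma$. Both hypotheses hold.

\emph{Perturbations.} By \eqref{eq:norm}, there are isometries $K_H:L^2(\R)\to\bch$ commuting with the shifts, given on derivatives by multiples of the Fourier multiplier $|\xi|^{1/2-H}$. Fix $q$ and $\alpha$ with $1/2<1/q<\alpha<1$, both close to one. Near $H=1/2$, the restriction of $K_H$ to a cell is continuous in $H$, in operator norm, as a map into $W^{\alpha,2}$ modulo constants. Indeed, $|\xi|^{\alpha-1/2-H}$ is continuous in $H$ for the supremum norm on $|\xi|\ge1$, and $|\xi|^{1/2-H}$ is continuous in $L^2([-1,1])$. Hence $K_H$ is also norm continuous for $\sup_k|\cdot|_k$.

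Write the reference instanton as $h=K_{1/2}u_*$. The implicit function argument of Lemma~\ref{lem:lin} then shows that $u\mapsto\Phi(K_Hu-h)$, on a ball around $u_*$, depends continuously in $C^2$ on $H$ and on the vector fields. Its zero set consists of unsafe controls, so the perturbed activation energy is at most $\ce+o(1)$. The proof of Lemma~\ref{lem:cpt}, applied along a sequence of perturbations, shows that the perturbed instantons converge strongly to $u_*$ after shifts.

These instantons lie in the zero set. Indeed, by the proof of Lemma~\ref{lem:pass}, nearby controls are safe where the function is negative and unsafe where it is positive. Their paths therefore stay near $\gamma$ and converge to the perturbed saddle.

After a further small shift, they are orthogonal to $\partial u_*$. On this slice $u_*$ is a non-degenerate constrained minimum, so each perturbed problem has only one critical point near $u_*$. This gives uniqueness up to shifts. The perturbed Hessian along the hypersurface is close in norm to the reference one, so its kernel has dimension at most one. By Lemma~\ref{lem:reg}, the kernel is spanned by the shift direction, which is Hypothesis~\ref{hyp:nondeg}.
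\end{proof}

\begin{remark}
Formula \eqref{eq:rate} can be checked against Kramers' rate. When $V$ is constant, $Q$ is continuous for a weighted supremum norm. Then $\mathsf A$ is of trace class and $\cz=\det(I-\mathsf A)^{-1/2}$.

Take $H=1/2$, $V=1$, and $V_0(y)=y^2-1$ near $\bar D$. Then $\gamma_t=\tanh t$ and $\dot h_t=2\cosh^{-2}t$, so that $\ce=8/3$ and $\|\partial h\|/\|h\|=2/\sqrt5$. The Riccati substitution reduces the eigenvalue problem for $\mathsf A$ to the P\"oschl--Teller equation $-\phi''+\phi=(2+4/a)\phi\cosh^{-2}t$. The eigenvalues are $a_j=4/(j(j+3))$ for $j\ge2$, and $\prod_j(1-a_j)=1/5$. Hence $\lambda_\ep=\pi^{-1}e^{-8/(3\ep^2)}$, which is the classical value
\[
\frac{\sqrt{W''(o)|W''(z)|}}{2\pi}\,e^{-2(W(z)-W(o))/\ep^2}\qquad\text{for }W(y)=y-y^3/3 .
\]
\end{remark}

\end{document}
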